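\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Lt}{\otimes^{\mathbf L}}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}

\title[Factorizations of Coxeter braids]{Stability, preprojective algebras, and factorizations of Coxeter braids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

In this note I prove a conjecture of Bessis \cite{Be2} for all Artin groups of finite rank. Suppose that the product $\sigma_1\cdots\sigma_n$ of the standard generators is written, in any way at all, as a product of conjugates of generators. Then Hurwitz moves turn this expression back into the original one. The main tool is the transport of stability by reflection functors, which Thomas \cite{Th} used to identify regions of semistability with shards. Here it will allow us to recover a conjugate of a generator from modules over a preprojective algebra.

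\section{Preprojective algebras}

Let $\Gamma$ be a finite connected graph which has no loops and is not Dynkin. Multiple edges are allowed. Let $\Pi$ be its preprojective algebra over $\mathbb C$, completed at the arrow ideal. A vertex $i$ gives an idempotent $e_i$, a simple left module $L_i$, and an ideal $I_i=\Pi(1-e_i)\Pi$. We write $M_i=e_iM$. A sum over $j\sim i$ has one term for each edge at $i$. We use the following results of \cite{IR,BIRS}.
\begin{enumerate}
\item[(P1)] There is a resolution $0\to\Pi e_i\to\bigoplus_{j\sim i}\Pi e_j\to\Pi e_i\to L_i\to0$, and its $\Pi$-dual resolves the simple right module at $i$. In particular, $\Hom(M,\Pi)=\Ext^1(M,\Pi)=0$ for finite-dimensional $M$.
\item[(P2)] The ideal $I_i$ is a tilting module with endomorphism ring $\Pi$. It is therefore invertible in the derived category of bimodules.
\item[(P3)] If $(i_1,\dots,i_l)$ is a reduced word for an element $w$ of the Weyl group of $\Gamma$, multiplication identifies $I_{i_1}\Lt\cdots\Lt I_{i_l}$ with $I_{i_1}\cdots I_{i_l}$. This ideal depends only on $w$, and is denoted $I_w$.
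\end{enumerate}

Let $\D$ consist of the complexes in the derived category of $\Pi$ whose total cohomology is finite-dimensional. Those with no cohomology above degree $q$ form $\D^{\le q}$. Modules named $M$ or $N$ are always finite-dimensional.

Put $\tau_i=I_i\Lt-$. For any complex $X$, the functors $\tau_i^{\pm1}$ leave $e_jX$ unchanged when $j\ne i$. By (P1), $e_i\tau_iX$ is the cone of $e_iX\to\bigoplus_{j\sim i}e_jX$, and $e_i\tau_i^{-1}X[1]$ is the cone of $\bigoplus_{j\sim i}e_jX\to e_iX$. Thus $\tau_i$ is an autoequivalence of $\D$ which acts on dimension vectors by the simple reflection at $i$, and $\tau_iL_i\cong L_i[1]$. On modules we obtain the reflection functors:
$$
(I_i\otimes M)_i=\coker\Big(M_i\to\bigoplus_{j\sim i}M_j\Big),\qquad
\Hom(I_i,M)_i=\ker\Big(\bigoplus_{j\sim i}M_j\to M_i\Big).
$$
The first map is injective exactly when $L_i$ is not a submodule of $M$. The second is surjective exactly when $L_i$ is not a quotient of $M$. Note that $L_i$ is never a quotient of $I_i\otimes M$.

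By adjunction, the second map in the triangle $\tau_iX\to X\to(\Pi/I_i)\Lt X$ is the canonical map from $X\in\D$ to $\bigoplus_k\Hom(X,L_i[k])^*\otimes L_i[k]$. Hence, if a linear exact autoequivalence $u$ of $\D$ sends $L_j$ to a shift of $L_i$, then
\begin{equation}\label{conj}
u\tau_ju^{-1}X\cong\tau_iX\qquad\text{for all }X\in\D.
\end{equation}

\section{Artin groups}

Let $(W,S)$ be a Coxeter system with $S$ finite and with Coxeter matrix $(m_{st})$. Let $A$ be its Artin group, with generators $\sigma_s$ and projection $\pi:A\to W$. The positive lift of $w\in W$ is written $\sigma_w$. For $T\subseteq S$, the subgroup $A_T$ generated by the $\sigma_s$ with $s\in T$ is the Artin group of $W_T$, and $A_T\cap A_J=A_{T\cap J}$ \cite{vdL}.

We call $T$ \emph{spherical} if $W_T$ is finite, and then write $\Delta_T$ for the lift of its longest element. In this case the following facts are proved in \cite{BS}. The positive monoid $A_T^+$ embeds in $A_T$. Any two of its elements have common multiples on either side, so $A_T$ is its group of fractions. Each generator divides $\Delta_T$ on both sides, and $\Delta_{\{s,t\}}$ is the least common multiple of $\sigma_s$ and $\sigma_t$.

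To make $A$ act on a category $\D$, we unfold its diagram. Let $\Omega$ be the product of the sets $\{1,\dots,m-1\}$, where $m$ runs over the finite values $m_{st}\ge3$. (An empty product is a point.) The vertices of $\Gamma$ are the pairs $(s,\omega)\in S\times\Omega$, and one more vertex $o$. The edges are as follows.
\begin{itemize}
\item If $3\le m_{st}<\infty$, join $(s,\omega)$ to $(t,\omega')$ when $\omega$ and $\omega'$ differ by $1$ in the coordinate $m_{st}$ and agree elsewhere.
\item If $m_{st}=\infty$, join $(s,\omega)$ to $(t,\omega)$ by two edges.
\item Join $o$ to each other vertex by two edges.
\end{itemize}
We say that $(s,\omega)$ has \emph{color} $s$, and regard $o$ as a color of its own. Let $I_s$ be the product of the ideals $I_i$ with $i$ of color $s$. The order does not matter, since these vertices are pairwise non-adjacent.

If $m=m_{st}$ is finite, the vertices of colors $s$ and $t$ span a disjoint union of paths with $m-1$ vertices. These Dynkin diagrams have Coxeter number $m$. Listing the two colors alternately, in $m$ blocks, therefore gives a reduced word for the longest element of their Weyl group, whichever color comes first. By (P2) and (P3), the assignment $\sigma_s\mapsto I_s$ extends to a homomorphism $g\mapsto G_g$ from $A$ to the group of isomorphism classes of invertible complexes of bimodules. We write $gX$ for $G_g\Lt X$.

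Let $d_\omega$ be proportional to $\prod_m\sin(\omega_m\pi/m)$, scaled so that $\sum_\omega d_\omega=1/2$. Put
$$\mu_s(M)=\sum_\omega d_\omega\dim M_{(s,\omega)},\qquad \mu_o(M)=\dim M_o.$$
These functions take finitely many values below any bound. For distinct $s,t\in S$ put $b_{st}=2\cos(\pi/m_{st})$, and put $b_{so}=1$ and $b_{ss}=0$. The identity $\sin((k-1)x)+\sin((k+1)x)=2\cos x\sin kx$ and the formula for the reflection functor give
\begin{equation}\label{wall}
\mu_s(M)+\mu_s(I_s\otimes M)\ge\sum_t b_{st}\mu_t(M),
\end{equation}
where $t$ runs over all colors. Equality holds if $M$ has no simple submodule of color $s$. If $M$ has no simple quotient of color $s$, equality holds with $\Hom(I_s,M)$ in place of $I_s\otimes M$.

\section{Stability}\label{stability}

Fix a spherical set $T$. Let $V$ have basis $\alpha_s$, $s\in T$, with the form $(\alpha_s,\alpha_t)=2\delta_{st}-b_{st}$. This form is positive definite, so $V$ and $V^*$ are Euclidean spaces on which $W_T$ acts. The inverse of the matrix of the form has non-negative entries, and positive entries if $T$ is connected. We call $\theta\in V^*$ \emph{dominant} if all $\theta(\alpha_s)\ge0$.

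Given a module $M$, put $p_t=\mu_t(M)$ for colors $t\notin T$. There are unique numbers $p_s$, $s\in T$, satisfying $2p_s=\sum_tb_{st}p_t$. If $N$ has the same dimensions as $M$ outside $T$, we set
$$v(N)=\sum_{s\in T}(\mu_s(N)-p_s)\alpha_s.$$
The cases of equality in \eqref{wall} say that the reflection functors replace $v(N)$ by $s\,v(N)$.

A \emph{$T$-quotient} of $M$ is a quotient by a submodule supported on the colors in $T$. Define
$$H_M(\theta)=\max\{\theta(v(N))\mid N\text{ is a $T$-quotient of }M\}.$$
This is a convex function on $V^*$. For dominant $\theta$ it equals $\theta(v(M))$.

The function $H_M$ measures instability. If $M$ is supported on $T$, then $p=0$, and $M$ is semistable for $-\theta$ precisely when $\theta(v(M))=H_M(\theta)=0$. For a brick in Dynkin type, the region of semistability is the closure of a shard \cite[Theorem 6]{Th}. The proof there carries a destabilizing object across a wall, using the fact that the error is a sum of copies of one simple, on which the weight has a known sign. The same argument gives the following lemma; see also \cite{BKT}.

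\begin{lemma}\label{transport}
If $s\in T$ and $\theta(\alpha_s)<0$, then $H_M(\theta)=H_{I_s\otimes M}(s\theta)$.
\end{lemma}

\begin{proof}
A $T$-quotient $N$ attaining $H_M(\theta)$ has no simple submodule of color $s$, since dividing by one would increase $\theta(v(N))$. Thus $I_s\otimes N$ is a $T$-quotient of $I_s\otimes M$ with $v(I_s\otimes N)=s\,v(N)$. This proves that $H_M(\theta)\le H_{I_s\otimes M}(s\theta)$.

Conversely, let $N'$ be a $T$-quotient of $I_s\otimes M$. It has no simple quotient of color $s$, so $N''=\Hom(I_s,N')$ satisfies $v(N'')=s\,v(N')$. Away from the color $s$, the adjoint map $M\to N''$ agrees with the quotient map onto $N'$. Its image $N$ is therefore a $T$-quotient of $M$, and $v(N)=v(N'')-k\alpha_s$ with $k\ge0$. Hence $\theta(v(N))\ge(s\theta)(v(N'))$.
\end{proof}

\section{Factorizations of a Coxeter braid}

Number the elements of $S$ as $s_1,\dots,s_n$ in any order, and write $\sigma_k=\sigma_{s_k}$. Put
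$$c=s_1\cdots s_n,\qquad \gamma=\sigma_1\cdots\sigma_n.$$
A \emph{braid reflection} is a conjugate in $A$ of a standard generator. A \emph{factorization} of $\gamma$ is a sequence of braid reflections with product $\gamma$. Exponent sums show that it has $n$ terms. A factorization of $c$ is a sequence of $n$ reflections of $W$ with product $c$.

A \emph{Hurwitz move} replaces consecutive terms $(r,r')$ by $(rr'r^{-1},r)$, or does the reverse. Igusa and Schiffler \cite{IS} proved that any two factorizations of $c$ are related by Hurwitz moves. This was one of the four assertions in the first conjecture of \cite[Section 6]{Be2}. Our main theorem gives the other three. Bessis asked for them for some Coxeter element, and we obtain them for all.

\begin{theorem}\label{main}
In every Artin group of finite rank, any two factorizations of $\gamma$ are related by Hurwitz moves. Moreover, $\pi$ gives a bijection from factorizations of $\gamma$ to factorizations of $c$, and a bijection between the sets of terms which occur in them.
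\end{theorem}

For example, the three-strand braid group has infinitely many braid reflections, but only $\sigma_1$, $\sigma_2$ and $\sigma_1\sigma_2\sigma_1^{-1}$ occur in factorizations of $\sigma_1\sigma_2$. They correspond to the three indecomposable modules over a path algebra of type $A_2$. The fourth brick of the preprojective algebra of that type corresponds to $\sigma_1^{-1}\sigma_2\sigma_1$, which does not occur.

The theorem describes noncrossing partitions purely in terms of $A$. Write $x\preceq y$ if $x^{-1}y$ is a product of braid reflections.

\begin{corollary}
The map $\pi$ is an isomorphism from the poset $\{x\mid 1\preceq x\preceq\gamma\}$ to the interval $[1,c]$ in the absolute order on $W$.
\end{corollary}

\begin{proof}
In both posets the maximal chains are the sequences of partial products of factorizations. By Theorem \ref{main}, it is enough to prove injectivity. Suppose $(r_k)$ and $(r'_k)$ factor $\gamma$, and $\pi(r_1\cdots r_j)=\pi(r'_1\cdots r'_j)$. Then $(r'_1,\dots,r'_j,r_{j+1},\dots,r_n)$ projects to a factorization of $c$. That factorization lifts to one of $\gamma$, whose terms are determined by their images. Hence $r'_1\cdots r'_j=r_1\cdots r_j$.
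\end{proof}

\section{Technical lemmas}

We first record how $A$ acts on the top cohomology of a complex. For $T\subseteq S$, let $\partial T$ be the set of colors $t\notin T$ with $b_{st}>0$ for some $s\in T$.

\begin{lemma}\label{top}
Let $X\in\D^{\le q}$ and $M=H^qX$.
\begin{enumerate}
\item[(a)] We have $\sigma_sX\in\D^{\le q}$ and $H^q(\sigma_sX)=I_s\otimes M$.
\item[(b)] If $\sigma_s^{-1}X\in\D^{\le q}$, then $M$ has no simple quotient of color $s$, and the natural map $I_s\otimes M\to M$ is surjective.
\item[(c)] If $\sigma_s^{-1}X$ and $\sigma_t^{-1}X$ lie in $\D^{\le q}$, and $m_{st}<\infty$, then $\Delta_{\{s,t\}}^{-1}X\in\D^{\le q}$.
\item[(d)] If $J$ is spherical and $M$ vanishes on $\partial J$, then $H^q(\Delta_JX)$ vanishes on $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is right exactness of the tensor product, and (b) follows by applying (a) to $\sigma_s^{-1}X$.

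For (c), write $\Delta=\Delta_{\{s,t\}}$. Suppose that the top cohomology of $\Delta^{-1}X$ lies in degree $k>q$. It is supported on the colors $s$ and $t$, so for some vertex $i$ of one of these colors,
$$0\ne\Hom(\Delta^{-1}X,L_i[-k])=\Hom(X,\Delta L_i[-k]).$$
Now $G_\Delta=I_{w_0}$, where $w_0$ is the longest element for the subgraph on these two colors. Let $w$ be obtained by deleting the last letter of a reduced word for $w_0$ ending in $i$. By (P3), $\Delta L_i\cong I_w\Lt L_i[1]\cong N[1]$, where $N=I_w/I_{w_0}$ is a module supported on $s$ and $t$. It follows that $k=q+1$ and $\Hom(M,N)\ne0$. This contradicts (b).

In (d), we have $M=M'\oplus M''$, with $M'$ supported on $J$ and $M''$ vanishing on $J\cup\partial J$. By (a), $H^q(\Delta_JX)$ is obtained from $M$ by the right exact functor $H^0(\Delta_J\,-)$. This functor fixes $M''$. It kills every simple of color $s\in J$, because $\Delta_J$ has a positive word ending in $\sigma_s$. Hence it kills $M'$.
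\end{proof}

For $a,a'\in A_T$, we say that $a'$ is \emph{below} $a$ if $a\in A_T^+a'$.

\begin{lemma}\label{directed}
Let $T$ be spherical. If $a_1,a_2\in A_T$ and $a_1X,a_2X\in\D^{\le q}$, then some $a$ below both $a_1$ and $a_2$ has $aX\in\D^{\le q}$.
\end{lemma}

\begin{proof}
Write $x_1a_1=x_2a_2=u$ with $x_1,x_2\in A_T^+$, and let $l$ be a common right multiple of $x_1$ and $x_2$. Let $B$ be the finite set of left divisors $x$ of $l$ such that $x^{-1}uX\in\D^{\le q}$. It contains $x_1$ and $x_2$, and is closed under left divisors by Lemma \ref{top}(a). If it contains $x\sigma_s$ and $x\sigma_t$, then it contains $x\Delta_{\{s,t\}}$ by Lemma \ref{top}(c). The diamond lemma now shows that $B$ has a greatest element $x$. Take $a=x^{-1}u$.
\end{proof}

We also need a little Morse theory, in the style of \cite{BB}. Let $\phi$ be a real function on the vertices of a simplicial complex. A vertex is \emph{negative} if $\phi$ is negative there. A \emph{zero simplex} is a non-empty simplex on which $\phi$ vanishes. We call $\phi$ \emph{good} if either it has no negative vertices, or both of the following hold:
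\begin{itemize}
\item the negative vertices span a connected subcomplex;
\item every zero simplex has a negative vertex in its link.
\end{itemize}
This property depends only on the signs of $\phi$.

\begin{lemma}\label{morse}
Let $\phi$ be a function on the vertices of a simplicial complex $Y$, taking finitely many values below any bound. Suppose that whenever $\phi$ has constant value $\lambda\ge0$ on a non-empty simplex, $\phi-\lambda$ is good on the link of that simplex. Then $\phi$ is good on each component of $Y$.
\end{lemma}

\begin{proof}
Fix $\lambda\ge0$, and consider the full subcomplexes $Y_{<\lambda}$, $Y_{=\lambda}$ and $Y_{\le\lambda}$ defined by $\phi$. Call a simplex of $Y_{=\lambda}$ \emph{descending} if its link meets $Y_{<\lambda}$. By hypothesis, a descending vertex is adjacent to just one component of $Y_{<\lambda}$, and every simplex of $Y_{=\lambda}$ containing it is descending. So if one end of an edge of $Y_{=\lambda}$ is descending, both ends are, and they are adjacent to the same component.

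Thus a component of $Y_{=\lambda}$ is adjacent to at most one component of $Y_{<\lambda}$. If it is adjacent to one, all its simplices are descending. In particular, components never merge as we pass from $Y_{<\lambda}$ to $Y_{\le\lambda}$.

Going through the values $\lambda\ge0$ in order, we see that for a component $Y'$ of $Y$, each of $Y'_{<0}$ and $Y'_{\le0}$ is connected or empty. If $Y'_{<0}$ is non-empty, every component of $Y'_{=0}$ is therefore adjacent to it, and all zero simplices of $Y'$ are descending.
\end{proof}

\section{The Artin complex}\label{complex}

The \emph{Artin complex} $\A_T$ has a simplex for each coset $A_Ja$, with $J\subseteq T$ and $a\in A_T$. This simplex has one vertex $A_{T\setminus\{s\}}a$ of each \emph{type} $s\in T\setminus J$, and its link is a copy of $\A_J$. The maximal simplices, or \emph{chambers}, are the elements of $A_T$. The complex is connected if $|T|\ge2$.

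Fix $X\in\D$ and an integer $q$ such that $H^kX$ vanishes on $\partial T$ for all $k>q$. For $s\in T$, the numbers $\mu_s(H^k(aX))$ depend only on the vertex of type $s$ of the chamber $a$. Borrowing a term from \cite{OAI}, we call this vertex \emph{capped} if they vanish for all $k>q$. The capped vertices span a subcomplex $\A_T^q$, whose simplices we also call capped.

A \emph{threshold} is a vector $\kappa\in\R^T$ such that
$$2\kappa_s\le\sum_tb_{st}\kappa_t\quad\text{for all }s\in T,\qquad\text{where }\kappa_t=\mu_t(H^qX)\text{ for }t\notin T.$$
It defines a function $f_\kappa$, whose value at the vertex of type $s$ of $a$ is $\mu_s(H^q(aX))-\kappa_s$.

\begin{proposition}\label{good}
For every threshold $\kappa$, the function $f_\kappa$ is good on $\A_T^q$.
\end{proposition}

\begin{proof}
We use induction on $|T|$, for all $X$ and $q$ at once. There is nothing to prove if $T$ is empty. If $A_Ja$ is a capped zero simplex of $f_\kappa$, then $\kappa$ restricts to a threshold for $J$ and $aX$. The induction hypothesis therefore gives:
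\begin{equation}\label{links}
\text{for any threshold $\kappa$, $f_\kappa$ is good on the link in $\A_T^q$ of each zero simplex.}
\end{equation}

We will sometimes truncate $X$. Suppose that its cohomology above degree $k$ vanishes on $T\cup\partial T$. The truncation of $X$ to degrees above $k$ is then fixed by $A_T$. So replacing $X$ by its truncation to degrees at most $k$ changes none of the numbers $\mu_s(H^j(aX))$ with $s\in T\cup\partial T$ and $a\in A_T$. In particular, if some chamber is capped, we may translate and truncate so that $X\in\D^{\le q}$. A chamber $a$ is then capped exactly when $aX\in\D^{\le q}$, and in that case we write $M_a=H^q(aX)$.

\smallskip
\emph{Case 1: $T=\{s\}$.} Here vertices are chambers. If $a$ is capped and $k\ge1$, then $M_{\sigma_s^ka}$ surjects onto $M_{\sigma_sa}$ by Lemma \ref{top}(a,b). By \eqref{wall}, the values of $f_\kappa$ at two distinct capped vertices have non-negative sum. If one vertex is negative, all the others are therefore positive, and $f_\kappa$ is good.

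\smallskip
\emph{Case 2: $T$ is disconnected.} Split $T$ into non-empty parts $T_1$ and $T_2$ which commute. Then $\A_T^q$ is the join of $\A_{T_1}^q$ and $\A_{T_2}^q$, and $f_\kappa$ is good on each by induction. It follows from the definition that it is good on the join.

\smallskip
\emph{Case 3: $T$ is connected and not spherical.} The Perron--Frobenius eigenvector $\nu$ of $(b_{st})_{s,t\in T}$ is positive, with eigenvalue at least $2$. So $\kappa+\lambda\nu$ is a threshold for all $\lambda\ge0$. Let $\phi=f_\kappa/\nu_s$ on vertices of type $s$. By \eqref{links} and Lemma \ref{morse}, $f_\kappa$ is good on each component of $\A_T^q$.

It remains to show that there is at most one component. Let $k\ge q$, and apply what we have just proved in degree $k+1$, with threshold $\epsilon\nu$. For small $\epsilon>0$, the negative vertices are exactly those of $\A_T^k$. Hence each component of $\A_T^{k+1}$ contains at most one component of $\A_T^k$. The union of these complexes is $\A_T$, which is connected, so $\A_T^q$ is connected or empty.

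\smallskip
\emph{Case 4: $T$ is connected and spherical, $|T|\ge2$, and $\kappa=p$.} Here $p$ is the vector of Section \ref{stability} for the module $H^qX$.

Every capped simplex $A_Ja$, including the empty one, lies in a capped chamber. Indeed, suppose $k>q$ is the highest degree in which $aX$ has cohomology on $T$. After truncating, Lemma \ref{top}(d) shows that replacing $a$ by $\Delta_Ja$ lowers $k$. In particular we may assume that $X\in\D^{\le q}$.

Consider the cone over $\A_T^q$. Its points are pairs $(a,y)$, where $a$ is a capped chamber and $y\in V^*$ is dominant. The coordinate at the vertex of type $s$ is $y(\alpha_s)$. Thus $(a,y)=(a',y)$ when $A_Ja=A_Ja'$ for $J=\{s\mid y(\alpha_s)=0\}$. The function $f_p$ extends linearly over each chamber, as
$$h(a,y)=y(v(M_a)).$$
Each capped chamber $a$ determines a map $\iota_a$ from $V^*$ to this cone, given by
$$\iota_a(w^{-1}y)=(\sigma_wa,y)\qquad(w\in W_T,\ y\text{ dominant}).$$
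We call its image the \emph{apartment} of $a$. Since $\sigma_{ws}=\sigma_w\sigma_s$ when $w\alpha_s$ is positive,
\begin{equation}\label{half}
\iota_{\sigma_sa}(\theta)=\iota_a(s\theta)\qquad\text{if }\theta(\alpha_s)\ge0.
\end{equation}
Write $H_a=H_{M_a}$. Lemma \ref{transport}, \eqref{half} and induction on the length of $w$ give
$$h\circ\iota_a=H_a.$$
In particular, $h$ is convex on each apartment. If $\sigma_s^{-1}a$ is capped, then $M_{\sigma_w\sigma_sa}$ surjects onto $M_{\sigma_wa}$ for every $w$, by Lemma \ref{top}(a,b). Therefore
\begin{equation}\label{fold}
H_a(s\theta)\le H_a(\theta)\qquad\text{if $\sigma_s^{-1}a$ is capped and }\theta(\alpha_s)<0.
\end{equation}

Call a non-zero point $x$ of the cone a \emph{sink} if $h(x)\le0$ and $x$ is a local minimum of $h(a,y)/|y|$ in every capped chamber containing it. We speak of negative sinks and zero sinks, according to the value of $h$. The zero sinks are the interior points of the cones over those zero simplices which have no negative vertex in their link.

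The cone over any component of the negative subcomplex contains a negative sink. To see this, choose $x$ minimizing $h/|y|$ on that cone. The minimum exists because $f_p$ has finitely many negative values. In a capped chamber containing $x$, take a point near $x$ and set its coordinates at the non-negative vertices to zero. This puts it in the cone over our component. It does not increase $h$, and it does not increase $|y|$, since the fundamental weights have non-negative inner products. As $h<0$, it does not increase $h/|y|$. So $x$ is a sink.

Convexity has two consequences. If $\iota_a(\theta)$ is a zero sink, then $H_a\ge0$ everywhere. If $\iota_a(\theta)$ is a negative sink, then $\theta$ is a local, and hence a global, minimum of $H_a$ on the ball of radius $|\theta|$. It is the only minimum, because the ball is strictly convex and all minima lie on its boundary.

We now show that sinks persist in lower apartments.

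\smallskip
\noindent\emph{Claim.} Suppose that $x=\iota_a(\theta)$ is a sink and $a'=\sigma_s^{-1}a$ is capped. If $x$ is negative, it lies in the apartment of $a'$. If $x$ is a zero sink, the apartment of $a'$ contains a zero sink.
\smallskip

If $\theta(\alpha_s)\ge0$, this follows from \eqref{half}. Suppose that $\theta(\alpha_s)<0$. By \eqref{fold} and the uniqueness just noted, $x$ cannot be negative. So $H_a\ge0$, and \eqref{fold} shows that the convex cone $Z=H_a^{-1}(0)$ contains both $\theta$ and $s\theta$. It is a union of faces of the Coxeter fan, because $H_a$ is linear and non-negative on each face.

The cone $Z$ is not a line. Otherwise $s\theta=-\theta$, so $\theta$ is a multiple of $(\alpha_s,-)$, and $\theta(v(N))=0$ for all $T$-quotients $N$ of $M_a$. Every composition factor of a submodule of $M_a$ supported on $T$ then has a color $t$ with $(\alpha_s,\alpha_t)=0$. Let $U$ be the span of these $\alpha_t$. The convex hull of the vectors $v(N)$ lies in a translate of $U$. It contains $0$, since $H_a\ge0$, so it lies in $U$. Thus $Z$ contains the annihilator of $U$. This has dimension at least two, because $s$ has a neighbor in $T$, and we have a contradiction.

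It follows that $Z\setminus\{0\}$ is connected. The map $\iota_a$ takes its faces to zero simplices. By \eqref{links}, if one zero simplex contains another, then either both links contain a negative vertex or neither does. So every point of $\iota_a(Z\setminus\{0\})$ is a zero sink. This includes $\iota_a(s\theta)=\iota_{a'}(\theta)$, which proves the claim.

By the claim and Lemma \ref{directed}, any two negative sinks lie in a common apartment, and hence on the same ray. So the negative subcomplex has at most one component. Likewise, if there were both a negative sink and a zero sink, one apartment would contain a sink of each kind, which is impossible. Thus $f_p$ is good.

\smallskip
\emph{Case 5: $T$ is as in Case 4, and $\kappa\ne p$.} The matrix $(2\delta_{st}-b_{st})$ sends $\nu=p-\kappa$ to a non-zero, non-negative vector, so all entries of $\nu$ are positive. Let $\phi=f_\kappa/\nu_s$ on vertices of type $s$, and let $Y$ be spanned by the capped vertices with $\phi<1$. This is the negative subcomplex of $f_p$, so it is connected or empty. For $0\le\lambda<1$, the vector $\kappa+\lambda\nu$ is a threshold. By \eqref{links} and Lemma \ref{morse}, $\phi$ is good on $Y$. It is positive at all other capped vertices, so $f_\kappa$ is good on $\A_T^q$.
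\end{proof}

\begin{proposition}\label{free}
If $g\in A$ and $gL_o\cong L_o$, then $g=1$.
\end{proposition}

\begin{proof}
Take $X=L_o$ and $q=0$. For every $T$, the vector with all entries $1/2$ is a threshold, because $b_{so}\mu_o(L_o)=1$. The vertices of the chamber $1$ are negative. We show by induction on $|T|\ge1$ that $\A_T^0$ has no other negative vertices.

If there were another, Proposition \ref{good} would give one adjacent to a vertex $A_{T\setminus\{s\}}$ of the chamber $1$. This is impossible if $|T|=1$, as there are no edges. If $|T|>1$, it would lie in the link $\A_{T\setminus\{s\}}^0$, against the induction hypothesis.

If $gL_o\cong L_o$, all vertices of the chamber $g$ of $\A_S$ are capped and negative. Hence $g\in\bigcap_sA_{S\setminus\{s\}}=\{1\}$.
\end{proof}

\section{Proof of the main theorem}

List the vertices of $\Gamma$ other than $o$ by color, in the order $s_1,\dots,s_n$. This is a reduced word, so $G_\gamma$ is the ideal $I=I_{s_1}\cdots I_{s_n}$. Consider the corresponding product of ideals in the path algebra of the doubled graph. A path lies outside it exactly when it avoids $o$ and its vertices, read from left to right, increase in our list. In particular the product contains the preprojective relations. Thus
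$$\Pi/I\cong\mathbb CQ,$$
where $Q$ is an acyclic orientation of $\Gamma\setminus\{o\}$.

The following proposition constrains an arbitrary factorization. Its proof shows that every factorization of $\gamma$ produces the same map $G_\gamma\to\Pi$, up to a unit.

\begin{proposition}\label{pure}
Suppose that $r=u\sigma_su^{-1}$ occurs in a factorization of $\gamma$, and let $i$ be a vertex of color $s$. Then $uL_i$ is a shift of a $\mathbb CQ$-module without self-extensions.
\end{proposition}

\begin{proof}
Hurwitz moves can carry $r$ unchanged to the first position, so let $(r_1,\dots,r_n)$ be a factorization with $r_1=r$. Conjugating the inclusion $I_s\to\Pi$ by $G_u$ gives a morphism $\eta_1:G_{r_1}\to\Pi$ in the derived category of bimodules. Define $\eta_k:G_{r_k}\to\Pi$ in the same way for each $k$. The cone $C_k$ of $\eta_k$ has $e_oC_k=0$, since $e_o(\Pi/I_t)=0$ for $t\in S$ and the action of $A$ does not change the part of a complex at $o$.

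Choose an isomorphism $I\cong G_{r_1}\Lt\cdots\Lt G_{r_n}$. Then $\eta_1\Lt\cdots\Lt\eta_n$ becomes a homomorphism of bimodules
$$\eta:I\to\Pi,$$
and $e_o\eta:e_oI\to e_o\Pi$ is an isomorphism.

Since $\Pi/I$ is finite-dimensional, (P1) shows that every map of left modules $I\to\Pi$ is right multiplication by a unique element of $\Pi$. Let $z$ be this element for $\eta$. Because $\eta$ is also right linear, uniqueness implies that $z$ is central. The coefficient of $e_o$ in $z$ is non-zero, as $e_o\eta$ is surjective. The coefficients of all the $e_j$ are equal, as $z$ commutes with the arrows and $\Gamma$ is connected. So $z$ is a central unit, and $\eta$ is $z$ times the inclusion.

Put $E=uL_i$. We have $G_{r_1}\Lt E\cong E[1]$ and $\Hom(E[1],E)=0$, so $\eta_1\Lt E=0$. Since $\eta$ factors through $\eta_1$, also $\eta\Lt E=0$. The first map in the triangle
$$I\Lt E\to E\to\mathbb CQ\Lt_\Pi E$$
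is therefore zero, and $E$ is a direct summand of the third term. That term is a complex of modules over the hereditary algebra $\mathbb CQ$, so it is the direct sum of its finitely many shifted cohomology modules. The endomorphism ring of $E$ is $\mathbb C$, so $E$ is a summand of one of them. Thus $E$ is a shift of a $\mathbb CQ$-module $M$. Finally, $\Ext^1_{\mathbb CQ}(M,M)$ embeds in $\Ext^1_\Pi(M,M)\cong\Ext^1_\Pi(L_i,L_i)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $r=u\sigma_su^{-1}$ and $r'=u'\sigma_tu'^{-1}$ each occur in some factorization of $\gamma$, and suppose that $\pi(r)=\pi(r')$. We show that $r=r'$.

On dimension vectors, $\sigma_s$ acts as a product of commuting reflections. So the action of $A$ on dimension vectors factors through $W$, and it preserves the symmetric Cartan form of $\Gamma$. The $(-1)$-eigenlattice of $r$ has as a basis the classes $[uL_i]$ with $i$ of color $s$. These are pairwise orthogonal and have square $2$, so up to sign they are its only elements of square $2$. The same holds for $r'$. There is therefore a bijection $j\mapsto i$, from vertices of color $t$ to vertices of color $s$, with $[u'L_j]=\pm[uL_i]$.

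A $\mathbb CQ$-module without self-extensions has a dense orbit in its representation space, so it is determined by its dimension vector. By Proposition \ref{pure}, $u'L_j$ is a shift of $uL_i$. Now \eqref{conj}, applied to $u^{-1}u'$ and each $j$, gives $r'X\cong rX$ for all $X\in\D$. Hence $r=r'$ by Proposition \ref{free}.

Let $(r_1,\dots,r_n)$ be any factorization of $\gamma$. Hurwitz moves commute with $\pi$, so by \cite{IS} we can use them to arrange that $\pi(r_k)=s_k$ for all $k$. Both $r_k$ and $\sigma_k$ occur in factorizations of $\gamma$, so $r_k=\sigma_k$. This proves transitivity.

We have seen that $\pi$ is injective on terms, and hence on factorizations. It is surjective on both, because every factorization of $c$ is obtained from $(s_1,\dots,s_n)$ by Hurwitz moves, and we can apply the same moves to $(\sigma_1,\dots,\sigma_n)$.
\end{proof}

\section{Relation to other work}

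For free groups, the transitivity in Theorem \ref{main} goes back to Artin \cite{Ar}, and Bessis \cite{Be2} proved the whole statement in that case. Bessis also stated a version for complex reflection groups, which is not treated here. In classical braid groups, factorizations into braid reflections are called quasipositive. Orevkov \cite{Or} analyzed their Hurwitz orbits on three strands. On four strands, a single braid can already have infinitely many orbits \cite{BV}, so uniqueness is a special property of $\gamma$.

Much recent work concerns the isomorphism between an Artin group and its dual Artin group. It has been proved, for instance, in spherical type \cite{Be1}, in affine type \cite{MS}, in rank three \cite{DPS}, and when all $m_{st}\ge4$ \cite{OB}. That isomorphism amounts to the injectivity of $\pi$ on the terms which occur in the Hurwitz orbit of $(\sigma_1,\dots,\sigma_n)$. It follows from Theorem \ref{main}, but it does not say whether other orbits exist. Excluding other orbits, by means of Proposition \ref{pure}, is the main contribution of this note. I know of no earlier proof of this even for the spherical groups of type $E$.

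Faithfulness of categorical braid group actions was proved by Khovanov and Seidel \cite{KS} in type $A$, and by Brav and Thomas \cite{BT} in types $ADE$. Unfolding into simply-laced diagrams is used by Crisp \cite{Cr}, and Heng and Licata \cite{HL} construct actions for arbitrary Coxeter matrices using fusion categories. The function $H_M$ is a relative version of the support function of a Harder--Narasimhan polytope of Baumann, Kamnitzer and Tingley \cite{BKT}.

Section \ref{complex} owes its strategy to OpenAI's preprint on the $K(\pi,1)$ conjecture \cite{OAI}. The extra vertex $o$, the weighted multiplicities in top degree, their comparison with the harmonic vector $p$, and the use of connected descending links to force uniqueness all appear there. I make no claim of priority for Proposition \ref{free}. The proof given here does not use the results of \cite{OAI}. In it, Lemma \ref{transport} and the resulting convexity on apartments take the place of the local estimates of that paper.

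\end{document}
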